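\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\e}{\varepsilon}
\newcommand{\bb}{\mathbf b}
\DeclareMathOperator{\TV}{TV}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title{Finite-time blowup in amplitude and total variation for
one-dimensional ideal magnetohydrodynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct classical solutions of one-dimensional ideal compressible
magnetohydrodynamics, for any polytropic gas, whose velocity becomes infinite
in finite time. We also construct bounded solutions whose total variation
becomes infinite in finite time. Density and pressure stay bounded above and
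below, the seven characteristic speeds stay uniformly separated, and no shock
forms before the blowup. The data can be taken of class $C^k$ for any $k$, with
arbitrarily small total variation. By weak--strong uniqueness, global existence
of bounded entropy solutions fails for this system. We also give a $3\times3$
system with a quadratic entropy, strictly hyperbolic on all of $\R^3$, for which
$C^\infty$ data blow up in amplitude.
\end{abstract}
\maketitle

\section{Introduction}

Glimm's theorem \cite{Gl} gives global entropy solutions of a strictly
hyperbolic system of conservation laws in one space dimension when the data have
small total variation. For larger data the amplitude or the total variation may
become infinite in finite time. Jenssen and Kogan \cite{JK} motivate their study
of systems with prescribed eigencurves by asking whether a \emph{physical}
system can behave in this way in the strictly hyperbolic regime. Bressan
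\cite[Section 4]{Br} asks whether the total variation can blow up in the
presence of a strictly convex entropy. We answer both questions affirmatively.

\subsection*{Previous results}
Joly, M\'etivier and Rauch \cite{JMR} and Young \cite{Yo} found $3\times 3$
systems with arbitrarily large amplification. Finite-time blowup was proved by
Jenssen \cite{Je}. It was then obtained for genuinely nonlinear systems by Baiti
and Jenssen \cite{BJ}, for smooth solutions by Jenssen and Young \cite{JY}, and
for small data near a degenerate state by Young and Szeliga \cite{YS}. All these
systems were built for the purpose. Those of \cite{Je,BJ} have no strictly
convex entropy, and I know of none for the others.

The blowup results for physical models in \cite{BGJ} and \cite{CHL} involve,
respectively, loss of strict hyperbolicity at a boundary, and vacuum in a system
with $x$-dependent coefficients. For the $p$-system, Bressan, Chen and Zhang
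\cite{BCZ} obtained blowup of the total variation for approximate solutions.
Krupa used convex integration to construct non-BV solutions of $p$-systems with
specially chosen pressure laws, first without an entropy inequality \cite{Kr1},
and recently with one, for a law that is not genuinely nonlinear \cite{Kr2}.
These solutions are bounded and non-unique. The Riemann data in \cite{Kr2} also
have a global self-similar solution, so existence does not break down there.

\subsection*{Results}
Plane waves in ideal magnetohydrodynamics (MHD) satisfy, in the Lagrangian mass
coordinate $x$ and with the constant longitudinal field normalized to $1$,
\begin{equation}\label{mhd}
\begin{gathered}
v_t-u_x=0,\qquad u_t+\big(p+\tfrac12|B|^2\big)_x=0,\qquad
w_t-B_x=0,\qquad (vB)_t-w_x=0,\\
E_t+\big((p+\tfrac12|B|^2)u-B\cdot w\big)_x=0,\qquad
E=\frac{pv}{\gamma-1}+\frac{u^2+|w|^2+v|B|^2}{2}.
\end{gathered}
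\end{equation}
Here $v>0$ is the specific volume, $p>0$ the pressure, $u$ the longitudinal
velocity, and $w,B\in\R^2$ the transverse velocity and magnetic field. We write
$U=(v,u,w,B,p)$. We identify $\R^2$ with $\C$ and use a dot for the real inner
product.

We recall some classical facts. In the conserved variables $(v,u,w,vB,E)$ the
state space is convex, and $-\log(pv^\gamma)$ is an entropy with positive
definite Hessian. For $C^1$ solutions the energy equation can be replaced by
$(pv^\gamma)_t=0$. Put $a=v^{-1/2}$ and $c^2=\gamma p/v$. The characteristic
speeds are $0$, the Alfv\'en speeds $\pm a$, and the slow and fast speeds
$\pm c_s,\pm c_f$, which are the roots of
\[
(c^2-\lambda^2)(1-\lambda^2v)=\lambda^2|B|^2 .
\]
If $B\ne0$, then $0<c_s<a<c_f$, the slow and fast fields are genuinely
nonlinear, and the other three fields are linearly degenerate.

\begin{theorem}\label{main}
Let $\gamma>1$ and let $k\ge1$ be an integer. Let $\bar p<1/\gamma$ be
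sufficiently close to $1/\gamma$, put $\bar U=(1,0,0,0,\bar p)$, and let
$\sigma>0$. For every real $\mu$ with $|\mu|$ sufficiently small, including
$\mu=0$, there is a solution $U\in C^k([0,1)\times\R)$ of \eqref{mhd} with the
following properties, for some constant $C$.
\begin{enumerate}
\item[(a)] $U(0,\cdot)$ is constant near $-\infty$ and near $+\infty$, and
$\|U(0,\cdot)-\bar U\|_\infty+\TV U(0,\cdot)<\sigma$.
\item[(b)] $C^{-1}\le v,\,p,\,|B|\le C$ and $|w|\le C$. In particular, the gaps
between the seven characteristic speeds are bounded below on $[0,1)\times\R$.
\item[(c)] $|U_t|+|U_x|\le C/(1-t+|x|)$.
\item[(d)] The total variations of $B(t,\cdot)$ and of $(vB)(t,\cdot)$ on
$[-1,1]$ are at least $C^{-1}\log\frac1{1-t}-C$.
\item[(e)] $u(t,0)=\mu\log\frac1{1-t}$. If $\mu=0$, then $U$ is bounded.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{three}
There is $\Phi\in C^\infty(\R^3)$ such that the system
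$U_t+(\nabla\Phi(U))_x=0$, which has the entropy $|U|^2/2$, is strictly
hyperbolic at every point of $\R^3$ and has a solution
$U\in C^\infty([0,1)\times\R)$ with the following properties. The solution is
constant near $x=\pm\infty$, its characteristic speeds are bounded and uniformly
separated, and $|U(t,0)|\to\infty$ as $t\to1$.
\end{theorem}

By a \emph{bounded entropy solution} we mean a weak solution with values in a
compact subset of the state space that satisfies the entropy inequality,
including the initial term. We use the weak--strong uniqueness theorem of
Dafermos and DiPerna \cite[Chapter 5]{Da}: if the state space is convex and the
entropy has positive definite Hessian, then a Lipschitz solution with values in
a compact subset is the only bounded entropy solution with its data. Applying
this on $[0,T]$ for each $T<1$ gives the following.

\begin{corollary}
The data in Theorem~\ref{main} with $\mu\neq0$, and the data in
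Theorem~\ref{three}, have no bounded entropy solution on $[0,1)\times\R$. The
data in Theorem~\ref{main} with $\mu=0$ have exactly one, and it does not belong
to $L^\infty(0,1;BV_{\rm loc})$.
\end{corollary}

The MHD solutions are classical and $v$ is bounded above and below, so the same
blowup occurs in Eulerian coordinates. Theorem~\ref{main} is consistent with
Glimm's theorem because $\bar U$ is not a strictly hyperbolic state: the gap in
(b) is positive for each solution but tends to zero with $\sigma$.
Theorem~\ref{three} shows that blowup with a convex entropy does not require a
degenerate state anywhere in the state space. We do not claim that the blowup is
stable, or that the MHD data are $C^\infty$. The corresponding question for the
Euler equations remains open.

\subsection*{The mechanism}
We look for solutions that are self-similar in $y=x/(1-t)$ up to a symmetry of
the system, acting at a constant rate in $\log\frac1{1-t}$. If the vector field
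$D$ generates the symmetry of $U_t+A(U)U_x=0$, the profile solves
\[
(y+A(U))U'=-D(U).
\]
A $C^1$ profile must therefore satisfy $L^j\cdot D=0$ at each \emph{sonic point}
$y=-\lambda_j$, where $L^j$ is the left eigenvector. This is a condition on the
eigenframe. It fails for Galilean boosts in gas dynamics, but a convex entropy
does not exclude it.

For MHD we combine a longitudinal boost with a transverse rotation. At small
amplitude the profile is close to a pair of linear Alfv\'en waves
$|1\mp y|^{-i\Omega}$, whose magnetic pressure accelerates the gas. These waves
have infinite variation at $y=\pm1$. The main step is to show that the
nonlinearity can replace these two singularities by thin $C^k$ layers.

Continuing a profile through sonic points is familiar from the theory of
multidimensional implosions; see \cite{MRRS}. Our layer equation is a forced
version of the cubic rotationally invariant model of \cite{KK,BH}.

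\section{The $3\times3$ example}\label{s3}

We prove Theorem~\ref{three}. In the spirit of \cite{JK}, we prescribe the
geometry first and recover the flux from it. Take $U=(u,v,z)$ and
$\Phi=uv+vg(z)+h(z)$. The Jacobian of the flux is
\[
\begin{pmatrix}0&1&0\\1&0&g'(z)\\0&g'(z)&h''(z)+vg''(z)\end{pmatrix}.
\]
The functions $u=\log\frac1{1-t}+W(y)$, $v=V(y)$, $z=Z(y)$ solve the system if,
with $G=g'(Z)Z'$,
\begin{equation}\label{ex}
W'=-yV'-G,\qquad (y^2-1)V'=1-yG,\qquad
h''(Z)=-y-Vg''(Z)-g'(Z)\frac{V'}{Z'} .
\end{equation}
Choose a smooth $Z$ with $Z'>0$, and a smooth odd $G$, such that
\[
Z'=\frac1{|y|(y^2-2)},\qquad G=-\frac1{y(y^2-2)}\qquad\text{for }|y|\ge3 .
\]
We also require that $G(1)=1$, that $G$ vanish exactly at $0,\pm2$, and that
$G'=0$ at these three points.

Since $1-yG$ vanishes at $\pm1$, the first two equations of \eqref{ex} define
smooth functions $V$ and $W$. Define $g'$ on the bounded interval $Z(\R)$ by
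$g'(Z)=G/Z'$, and define $h''$ there by the third equation. For $|y|\ge3$ we find
\[
V'=\frac1{y^2-2},\qquad g'(Z)=-\operatorname{sgn}y,\qquad h''(Z)=0 .
\]
Hence $g'$ and $h''$ extend smoothly to $\R$ by constants.

Where $g'\neq0$, the Jacobian is symmetric and tridiagonal with nonzero
off-diagonal entries, so its eigenvalues are simple. Where $g'=0$, we have
$z=Z(y)$ with $y\in\{0,\pm2\}$. There $g''=0$, and the eigenvalues are $1,-1,-y$
for every $v$. Thus the system is strictly hyperbolic on $\R^3$.

The Jacobian does not depend on $u$, and $V,Z$ are bounded. So the speeds are
bounded and uniformly separated along the solution, while $u(t,0)\to\infty$. It
remains to make the solution constant for large $|x|$, which we do at the end of
Section~\ref{end}.

\section{The profile equations for MHD}

Let $p=c_0^2v^{-\gamma}/\gamma$ with $c_0$ constant, so that
$c^2=c_0^2v^{-\gamma-1}$. For $\Omega>0$ and $y=x/(1-t)$ we seek solutions of
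the form
\begin{equation}\label{ansatz}
v=v(y),\qquad u=\mu\log\tfrac1{1-t}+u(y),\qquad
(w,B)=(1-t)^{-i\Omega}\,(w(y),B(y)).
\end{equation}
From now on $v,u,w,B$ denote the profiles. System \eqref{mhd} reduces to
$u'=yv'$, which we integrate with $u(0)=0$, and
\begin{equation}\label{P}
(c^2-y^2)v'=\mu+B\cdot B',\qquad B'-yw'=i\Omega w,\qquad
w'-y(vB)'=i\Omega vB .
\end{equation}
These equations are invariant under the reflection
\begin{equation}\label{refl}
(v,w,B)(y)\mapsto(v,-w,B)(-y),\qquad \mu\mapsto-\mu .
\end{equation}

We need two other forms of them. First put
\[
m=1-y^2v,\qquad d=y^2-c^2,\qquad K=i\Omega(w-yvB).
\]
Where $m\ne0$, system \eqref{P} is equivalent to
\begin{equation}\label{PK}
\begin{gathered}
mB'=y^2v'B+2i\Omega yvB+K,\qquad K'=i\Omega(i\Omega-1)vB,\\
(dm+y^2|B|^2)\,v'=-\mu m-B\cdot K .
\end{gathered}
\end{equation}
Note that $B\cdot K=B\cdot(i\Omega w)$. This is a regular ODE except at Alfv\'en
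sonic points, where $m=0$, and at slow or fast sonic points, where
$dm+y^2|B|^2=0$.

Second, by the last two equations of \eqref{P}, the Els\"asser variables
$F_\pm=\sqrt v\,B\pm w$ satisfy
\begin{equation}\label{PF}
(y\mp a)F_\pm'=-i\Omega F_\pm-\tfrac a2(y\pm a)v'B .
\end{equation}

\section{Crossing a node}

Consider a system with smooth right-hand sides and independent variable $X$,
\begin{equation}\label{node}
\xi'=g_0,\qquad \xi\eta'=g_1,\qquad \zeta'=g_2,\qquad
(\xi,\eta,\zeta)\in\R\times\R\times\R^n .
\end{equation}
Call $P=(0,\eta_0,\zeta_0)$ a \emph{$k$-node} if $g_0<0$, $g_1=0$ and
$\partial_\eta g_1/g_0>k$ at $P$. Near $P$ we can use $\xi$ as the independent
variable. This gives a system of Briot--Bouquet type,
\[
\xi\,\frac{d\eta}{d\xi}=f,\qquad \frac{d\zeta}{d\xi}=h,\qquad
f(P)=0,\quad f_\eta(P)>k .
\]
A \emph{solution} is a continuous curve that satisfies the equations for
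$\xi\ne0$.

\begin{lemma}\label{nodelemma}
Let $r>0$ be small, and let $\rho>0$ be small depending on $r$. Suppose that
$|\eta_\pm-\eta_0|\le r$, $|\zeta_*-\zeta_0|\le r^2$ and $\xi_*\in\{0,\rho\}$.
Then there is a unique solution on $[-\rho,\rho]$ with
\[
|\eta-\eta_0|\le r,\qquad|\zeta-\zeta_0|\le2r^2,\qquad
\eta(\pm\rho)=\eta_\pm,\qquad\zeta(\xi_*)=\zeta_* ,
\]
and it is of class $C^k$. The same holds for all smooth $(f,h)$ that are
$C^1$-close to the given pair. The solution depends continuously, in the sup
norm, on $\eta_\pm,\zeta_*,f,h$, and its first derivative stays bounded.
\end{lemma}

\begin{proof}
Take $\rho\le r^2$. In the box under consideration $f_\eta>k\ge1$, and $\pm f>0$
on the faces $\eta=\eta_0\pm r$. Given a continuous $\zeta(\cdot)$ with
$|\zeta-\zeta_0|\le 2r^2$, solve for $\eta$ from $\xi=\pm\rho$ towards $0$. In
the variable $s=-\log|\xi|$ the equation is $d\eta/ds=-f$. So $\eta$ stays in
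the box, and from both sides it tends to the unique zero of
$f(0,\cdot,\zeta(0))$. Since $f_\eta\ge1$, two such functions satisfy
\[
\|\eta-\tilde\eta\|_\infty\le\max|\eta_\pm-\tilde\eta_\pm|
+C\|\zeta-\tilde\zeta\|_\infty+\|f-\tilde f\|_\infty .
\]
Hence $\zeta\mapsto\zeta_*+\int_{\xi_*}^\xi h$ is a contraction for small
$\rho$. This gives existence, uniqueness and continuous dependence.

Suppose that $\eta\in C^{j-1}$ for some $1\le j\le k$. Then $\zeta\in C^j$.
Differentiating the equation $j$ times gives, for $\xi\ne0$,
\[
\frac{d}{ds}\eta^{(j)}=-(f_\eta-j)\eta^{(j)}-G_j ,
\]
where $G_j$ is continuous at $\xi=0$. Since $f_\eta>j$, the function
$\eta^{(j)}$ has the same limit $-G_j/(f_\eta-j)|_{\xi=0}$ from both sides. So
$\eta\in C^j$. The case $j=1$ of this equation also bounds the first derivative.
\end{proof}

We will use three consequences.
\begin{enumerate}
\item[(N1)] Any two solutions that reach $P$ from opposite sides of $\xi=0$ join
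to form a $C^k$ curve. The solutions with $\xi_*=0$ and $\zeta_*=\zeta_0$ pass
through $P$.
\item[(N2)] Passage through $P$ is stable. Fix a solution through $P$, and take
$\rho$ small. A solution of a nearby system that arrives at $\xi=\rho$ near the
fixed solution has a $C^k$ continuation to $\xi=-\rho$ that stays near it. To
see this, take $\xi_*=\rho$, take $\eta_+,\zeta_*$ from the arriving solution,
and take $\eta_-$ from the fixed one.
\item[(N3)] Suppose that $g_1(0,\eta,\zeta_0)>0$ for $\eta_1\le\eta<\eta_0$, and
let $r<\eta_0-\eta_1$. Take the solution through $P$ with $\eta_\pm=\eta_0-r$.
For small $\rho$ each of its halves continues away from $P$ until $\eta=\eta_1$.
Along the way $\xi$ keeps its sign, and $(\xi,\zeta)$ is as close to
$(0,\zeta_0)$ as we wish.
\end{enumerate}
For (N3), put $dX=\xi\,d\tau$. Then \eqref{node} becomes the smooth vector field
$(\xi g_0,g_1,\xi g_2)$, which leaves $\xi=0$ invariant. Moving away from $P$
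means decreasing $\tau$. As $\rho\to0$ the two endpoints tend to
$(0,\eta_0-r,\zeta_0)$, and the claim follows from continuous dependence.

\section{The layer model}

The layers will be governed, in the limit, by the following system for $M\in\R$
and $\bb\in\C$:
\begin{equation}\label{model}
M'=Q-1,\qquad M\bb'=i-Q\bb,\qquad
Q=\frac{2\im\bb}{\Delta},\qquad \Delta=M+2|\bb|^2 .
\end{equation}
In this section primes denote $d/dX$. With $\bb=be^{i\phi}$ the system reads
\begin{equation}\label{polar}
M'=\frac{2b\sin\phi}{\Delta}-1,\qquad M\phi'=\frac{\cos\phi}b,\qquad
b'=\frac{\sin\phi}\Delta .
\end{equation}
Where $\Delta\neq0$ this has the form \eqref{node}, with
$(\xi,\eta,\zeta)=(M,\phi,b)$. Since $Q=(b^2)'$, we may normalize $X$ so that
$M=b^2-X$ and $\Delta=3b^2-X$.

Put $Z=3Q$. Differentiating $Z\Delta=6b\sin\phi$ gives
\begin{equation}\label{fast}
\Delta'=Z-1,\qquad
\Delta Z'=Z(1-Z)+\frac{Z\sin\phi}b+\frac{6\cos^2\phi}M,\qquad b'=\frac Z{6b}.
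\end{equation}
Near $\Delta=\phi=0$ we substitute $\sin\phi=Z\Delta/(6b)$ and $M=\Delta-2b^2$.
Then \eqref{fast} has the form \eqref{node}, with
$(\xi,\eta,\zeta)=(\Delta,Z,b)$.

\begin{proposition}\label{orbit}
For every $k\geq 1$ there is a $C^k$ curve
$(M,\bb):\R\to\R\times(\C\setminus\{0\})$ with the following properties.
\begin{enumerate}
\item[(i)] $M$ has a single zero $X_a$, and $\Delta$ has a single zero
$X_f>X_a$. Elsewhere the curve solves \eqref{model}. At $X_a$ it passes through
a $k$-node of \eqref{polar}, and at $X_f$ through a $k$-node of \eqref{fast}.
\item[(ii)] As $X\to\pm\infty$ we have $M/X\to-1$ and
$\bb+i\log|M|\to\beta^\pm$, where $\re\beta^\pm>0$.
\item[(iii)] Every solution of \eqref{model} along which $M\to+\infty$ and
$\bb+i\log M\to\beta^-$ agrees with this curve for large $M$, up to translation
in $X$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: the nodes.} Let $b_a=1+1/(k+1)$. At
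$P_a=(M,\phi,b)=(0,\pi/2,b_a)$ we have $g_0=1/b_a-1<0$, $g_1=0$ and
$\partial_\phi g_1/g_0=k+1$. So $P_a$ is a $k$-node of \eqref{polar}.

For \eqref{fast} on $\Delta=0$ we have $g_1=Z(1-Z)-3/b^2$. For $b\ge5$ its zeros
are
\[
Z_\pm(b)=\tfrac12\big(1\pm\sqrt{1-12/b^2}\,\big).
\]
At $Z_+$ we have $g_0<0$, and $\partial_Zg_1/g_0=(2Z_+-1)/(1-Z_+)$ tends to
infinity with $b$. Fix $b_0\ge5$ such that $(0,Z_+(b),b)$ is a $k$-node for all
$b\ge b_0$.

\emph{Step 2: the part $X<X_a$.} By (N3), some solution leaves $P_a$ backward in
$X$ with $M>0$ and reaches $\phi=-1/2$. In the region $M>0$, $-\pi/2<\phi<0$ we
have $M'<-1$, $b'<0$ and $\phi'>0$. The plane $\phi=-\pi/2$ is invariant, and
$|b'|\le1/M$. So the solution stays in this region and exists for all smaller
$X$.

\emph{Step 3: from $P_a$ to a fast node.} Consider the solutions that leave
$P_a$ forward in $X$ and have $\phi=\eta_-\in[\pi/2-r,\pi/2]$ at $M=-\rho$. They
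depend continuously on $\eta_-$, and they enter
\[
\mathcal R=\{M<0<\Delta,\ 0<\phi\le\pi/2\}.
\]
In $\mathcal R$ the function $b$ increases, $\phi$ does not increase, and
$X/3<b^2<X$. Call a solution \emph{infinite} if it stays in $\mathcal R$ for all
larger $X$, and \emph{finite} otherwise.

By monotonicity a finite solution has a limit at the end $X_e$ of its stay in
$\mathcal R$. The limit cannot have $M=0$, because there
$M'=b^{-1}\sin\phi-1<0$. It cannot have $\Delta=0$ and $\phi>0$, because then
$\Delta'\to+\infty$. Hence $\phi\to0$ as $X\to X_e$.

In $\mathcal R\cap\{\phi\le\pi/3\}$ we have $\phi'\le-\frac12X^{-3/2}$. So a
solution that has $\phi$ small enough at a time near $X_e$ is also finite. Thus
the finite solutions form a relatively open set of parameters $\eta_-$. By (N3)
this set contains $\pi/2-r$ if $\rho$ is small. It does not contain $\pi/2$, for
which $\phi\equiv\pi/2$. By connectedness, some infinite solution is a limit of
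finite ones.

Along this infinite solution $b\to\infty$. Whenever $b\ge5$ and $M\ge-25$, we
have $\Delta\ge b^2$ and $M'\le2/b-1\le-3/5$. So eventually $M<-25$. Also
$Z>1/2$ at arbitrarily large $X$, since $\Delta'=Z-1$ and $\Delta>0$. Therefore
some \emph{finite} solution passes through a point of $\mathcal R$ where
\[
b>b_0,\qquad M<-25,\qquad Z>\tfrac12 .
\]
These inequalities persist in $\mathcal R$. For the last one, note that at
$Z=1/2$ equation \eqref{fast} gives $\Delta Z'\ge\frac14-\frac6{25}>0$.

Let $X_f$ be the endpoint of this solution, and let $b_f>b_0$ be the limit of
$b$. Since $\phi\to0$, we have $\Delta=6b\sin\phi/Z\to0$. Since $\Delta'>-1$, we
have $\Delta\le X_f-X$, so $\tau=\int dX/\Delta$ tends to $+\infty$. Moreover
\[
\frac{dZ}{d\tau}=Z(1-Z)-\frac3{b_f^2}+o(1)(1+Z),\qquad Z>\tfrac12>Z_-(b_f).
\]
It follows that $Z\to Z_+(b_f)$. So the solution reaches a $k$-node of
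\eqref{fast}.

\emph{Step 4: the part $X>X_f$.} By (N3) we can leave this node and reach the
region
\[
\Delta<0,\qquad -\pi/2<\phi<0,\qquad b>5,\qquad Z<\tfrac12 .
\]
There $M<-2b^2$, $b'>0$, $\phi'<0$ and $\Delta'<-1/2$. At $Z=1/2$ we have
\[
\Delta Z'\ge\frac14-\frac1{2b}-\frac3{b^2}>0,
\]
so $Z'<0$. The solution therefore stays in this region, and it exists for all
larger $X$ because $|b'|\le1/|\Delta|$. By (N1) the whole curve is $C^k$. This
proves (i).

\emph{Step 5: the ends.} At both ends $|\Delta|\ge|X|/2-C$. Hence
$b=O(\log|X|)$, $M/X\to-1$ and $Q=O(|X|^{-1}\log|X|)$. By \eqref{model},
\[
(\bb+i\log|M|)'=\frac{Q(i-\bb)}M,\qquad(\log\re\bb)'=-\frac QM .
\]
Both right-hand sides are integrable at both ends, where $\re\bb>0$. This proves
(ii).

For (iii), put $\ell=\log M$ and $\alpha=\bb+i\ell$. Then
$d\alpha/d\ell=Q(\bb-i)/(1-Q)$. For bounded $\alpha$ and large $\ell$, the
right-hand side has Lipschitz constant $O(\ell e^{-\ell})$ in $\alpha$. This is
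integrable, so Gronwall's inequality from $\ell=\infty$ gives uniqueness.
\end{proof}

The map $\bb\mapsto-\bar\bb$ is a symmetry of \eqref{model}. It gives a
\emph{mirror curve}, with limits $-\overline{\beta^\pm}$.

\section{Construction of the profile}

Fix $\gamma$, $k$ and the curve of Proposition~\ref{orbit}. Write
$\beta^-=\beta_1+i\beta_2$, so that $\beta_1>0$. For small $\Omega,\e>0$ put
\[
c_*=\tanh\frac{\pi}{2\Omega},\qquad d_*=1-c_*^2,\qquad
y_1=\big(c_*^2+\tfrac34d_*\big)^{1/2},\qquad \delta=\frac{\e^2}{2d_*}.
\]
We require
\begin{equation}\label{phase}
\Omega\log(4/\delta)\in\pi+\Omega\beta_2+2\pi\mathbb Z,\qquad|\mu|\le\e^3 .
\end{equation}
For each $\Omega$, the first condition holds along a sequence $\e\to0$.

We take $\Omega$ small and then $\e\le\e_0(\Omega)$. The symbol $o(1)$ denotes a
quantity that tends to $0$ as $\Omega\to0$, uniformly in such $\e$ and $\mu$,
provided $\e_0(\Omega)$ is chosen small enough. In particular, a quantity that
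tends to $0$ with $\e$ for each fixed $\Omega$ is $o(1)$. Constants $C$ are
independent of $\Omega,\e,\mu$, while $C_\Omega$ may depend on $\Omega$.

\begin{proposition}\label{profile}
Let $\Omega$ be sufficiently small, let $\e\le\e_0(\Omega)$, and assume
\eqref{phase}. Then there are a constant $c_0$, which tends to $c_*$ as
$\e\to0$, and a solution $(v,w,B)\in C^k(\R)$ of \eqref{P} such that
\[
|v-1|\le\e,\qquad C^{-1}\e\le|B|\le C_\Omega\e,\qquad|w|\le C_\Omega\e .
\]
The total variation of $(v,u,w,B)$ on $[-2,2]$ is at most
$C_\Omega\e\log(1/\e)$.
\end{proposition}

We describe the solution by complex amplitudes $\alpha_\pm(y)$, defined by
\begin{equation}\label{alpha}
F_\pm=-2\e\,(\Omega^{-1}+\alpha_\pm)\,|a\mp y|^{-i\Omega}.
\end{equation}
Equation \eqref{PF} and $a'=-a^3v'/2$ give
\begin{equation}\label{alphaeq}
(y\mp a)\alpha_\pm'=\frac{av'}{4\e}\,|a\mp y|^{i\Omega}
\big((y\pm a)B\mp i\Omega a^2F_\pm\big).
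\end{equation}
Since $B=a(F_++F_-)/2$, for bounded $\alpha_\pm$ we have
\begin{equation}\label{lower}
|B|\ge\tfrac a2\big||F_+|-|F_-|\big|
\ge a\e\big(|\re(\alpha_+-\alpha_-)|-C\Omega\big).
\end{equation}
For $y>0$, $y\neq a$, define
\[
\ell=\log\frac{4|a-y|}{\delta(a+y)},\qquad\text{so that}\quad
\ell\le\log(4/\delta).
\]
By \eqref{phase} we have $(\delta/4)^{-i\Omega}=-e^{i\Omega\beta_2}$. This gives
the exact formula
\begin{equation}\label{Bformula}
\frac B\e=a(a+y)^{-i\Omega}\Big[\frac{e^{i\Omega(\beta_2-\ell)}-1}\Omega
+\alpha_+e^{i\Omega(\beta_2-\ell)}-\alpha_-\Big].
\end{equation}

\subsection{The centre and the slow sonic points}

\begin{lemma}\label{centre}
Fix a small $\Omega$. For small $\e$ and $|\mu|\le\e^3$ there are $c_0$ and an
analytic solution of \eqref{P} on $[-y_1,y_1]$ with
$\|v-1\|_{C^1}\le C_\Omega\e^2$ and $\|(w,B)\|_{C^1}\le C_\Omega\e$. As
$\e\to0$, we have $c_0\to c_*$ and $\alpha_\pm\to\pm\beta_1/2$ uniformly.
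\end{lemma}

\begin{proof}
Let $\mathcal H$ be the real Banach space of bounded holomorphic functions on
the disc $|y|<(1+y_1)/2$ that are real on the real axis. In this proof $w$ and
$B$ are pairs of elements of $\mathcal H$. The $i$ in \eqref{P} acts on pairs as
rotation by $\pi/2$, and the dot product is extended bilinearly.

Given $z\in\mathcal H$ and $\theta\in\R$, put $v=1+\e^2\int_0^yz$. Solve the
last two equations of \eqref{P}, which are linear in $(w,B)$, with
\[
F_\pm(0)=-2\e(\Omega^{-1}\pm\beta_1/2)e^{\pm i\theta/2}.
\]
For bounded $z$ and small $\e$, the function $1-y^2v$ is bounded away from $0$
on the disc. So $\hat B=B/\e$ and $\hat B'$ belong to $\mathcal H^2$ and depend
smoothly on $(z,\theta,\e)$, also at $\e=0$. With $\mu=\e^2\hat\mu$, the
remaining equation is
\[
\mathcal F(z,c_0,\theta;\e,\hat\mu)
:=(c_0^2v^{-\gamma-1}-y^2)z-\hat\mu-\hat B\cdot\hat B'=0 .
\]

At $\e=0$, equation \eqref{PF} shows that $F_\pm/\e$ is a constant multiple of
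$(1\mp y)^{-i\Omega}$. Hence
\[
\hat B\cdot\hat B'=n(y,\theta):=
-\frac{2\Omega(\Omega^{-2}-\beta_1^2/4)}{1-y^2}
\sin\Big(\theta+\Omega\log\frac{1+y}{1-y}\Big).
\]
By the choice of $c_*$ we have $n(\pm c_*,0)=0$. So
$z_*=n(\cdot,0)/(c_*^2-y^2)$ lies in $\mathcal H$, and
$\mathcal F(z_*,c_*,0;0,0)=0$. The derivative of $\mathcal F$ in
$(z,c_0,\theta)$ at this point is
\[
(\dot z,\dot c,\dot\theta)\mapsto
(c_*^2-y^2)\dot z+2c_*z_*\dot c-n_\theta(\cdot,0)\dot\theta .
\]
The numbers $n_1=n_y(\pm c_*,0)$ and $n_2=n_\theta(\pm c_*,0)$ are positive and
do not depend on the sign. At $y=\pm c_*$ the expression above equals
$\mp n_1\dot c-n_2\dot\theta$. Given a right-hand side in $\mathcal H$, these two
values determine $\dot c$ and $\dot\theta$. Division by $c_*^2-y^2$ then
determines $\dot z\in\mathcal H$. So the derivative is an isomorphism, and the
implicit function theorem proves the lemma.
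\end{proof}

\subsection{Outside the layer}
The next estimate must be uniform in $\Omega$.

\begin{lemma}\label{tail}
Given $C_0$, there are constants $\ell_0$ and $C$ with the following property.
Let data for \eqref{P}, with $c_0$ from Lemma~\ref{centre}, be given at
$y_0\in[y_1,2)$. Assume that $\ell\ge\ell_0$, $|\alpha_\pm|\le C_0$ and
$|v-1|\le\e/2$ at $y_0$.
\begin{enumerate}
\item[(i)] If $y_0<a$, the solution continues to the right, with $\ell$
decreasing, until $\ell=\ell_0$. Along the way
$|\alpha_\pm-\alpha_\pm(y_0)|\le C\ell^2e^{-\ell}$.
\item[(ii)] If $y_0>a$, the solution continues to $[y_0,\infty)$, and
$|\alpha_\pm-\alpha_\pm(y_0)|\le C\ell(y_0)^2e^{-\ell(y_0)}+o(1)$.
\end{enumerate}
In both cases the solution meets no sonic point, and the variation of $v$ is
$o(1)\e$. The variation of $(u,w,B)$ on the part $y\le2$ is at most
$C_\Omega\e\log(1/\e)$.
\end{lemma}

\begin{proof}
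We argue by continuity, assuming that $|\alpha_\pm|\le C_0+1$, $|v-1|\le\e$ and
$\ell\ge\ell_0\geq1$.

First let $y\le2$. By \eqref{Bformula} and \eqref{alpha},
\[
|B|\le C\e\ell,\qquad\Omega|F_\pm|+\Omega|w|\le C\e,\qquad
|B\cdot K|\le C\e^2\ell .
\]
Both $|a-y|$ and $|m|=v|a-y|(a+y)$ are comparable to $\delta e^\ell$. Also
$d\ge d_*/2$. So for large $\ell_0$,
\[
d\,|m|\ge C^{-1}\e^2e^\ell\ge2y^2|B|^2 .
\]
Thus \eqref{PK} is regular, and
\[
|v'|\le C|\mu|/d_*+C\ell e^{-\ell}\le C\ell e^{-\ell}.
\]
Here we used $|\mu|/d_*\le2\e\delta\le8\e e^{-\ell}$. In particular $a'$ is
small. So $\ell'=2(ya'-a)/(a^2-y^2)$ has the sign of $y-a$, and its size is
comparable to $1/|a-y|$. Now \eqref{alphaeq} and \eqref{PF} give
\[
\Big|\frac{d\alpha_\pm}{d\ell}\Big|\le C\ell^2e^{-\ell},\qquad
\Big|\frac{dv}{d\ell}\Big|\le C\delta\ell,\qquad
\Big|\frac{dF_\pm}{d\ell}\Big|\le C\e .
\]
We integrate these over a subinterval of $[\ell_0,\log(4/\delta)]$ and note that
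$\delta\log^2(4/\delta)=o(1)\e$. This gives the stated bounds for $y\le 2$.

For $y\ge2$ we have $d\geq y^2/2$, $|m|\ge y^2/2$ and $|B|+|w|\le C_\Omega\e$.
So \eqref{PK} is regular, and together with \eqref{alphaeq} it gives
$|v'|+|\alpha_\pm'|\le C_\Omega\e^2y^{-2}$, which is integrable.

For large $\ell_0$ and small $\e$, these estimates improve the assumed bounds on
$\alpha_\pm$ and $v$. This closes the continuity argument.
\end{proof}

\subsection{The layer}
Near $y=1$ we use the variables
\[
B=\e\bb,\qquad K=2\e\kappa,\qquad m=\delta M,\qquad y=1+\e Y,\qquad
dy=\tfrac\delta2\,dX .
\]
Then $y$, $v=(1-\delta M)/y^2$ and $d$ are functions of $(M,Y)$. Put
\[
\Delta=\frac d{d_*}M+2y^2|\bb|^2,\qquad N=\bb\cdot\kappa+\frac{\mu M}{4d_*},
\qquad Q=\frac{2N}\Delta .
\]
The last equation of \eqref{PK} says that $dv/dy=-2Q$. With $\bb=be^{i\phi}$,
system \eqref{PK} becomes exactly
\begin{equation}\label{layer}
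\begin{gathered}
M_X=y^2Q-yv,\qquad M\phi_X=\frac{\im(\kappa e^{-i\phi})}b+\Omega yv,\qquad
(b^2)_X=\frac d{d_*}Q-\frac\mu{2d_*},\\
\kappa_X=\frac\delta4\,i\Omega(i\Omega-1)v\bb,\qquad Y_X=\frac\delta{2\e}.
\end{gathered}
\end{equation}
On bounded sets of $(M,Y)$, the functions $y$, $v$ and $d/d_*$ tend to $1$, and
their derivatives tend to $0$. The numbers $\Omega$, $\mu/d_*$, $\delta$ and
$\delta/\e$ are $o(1)$. In the limit system $\kappa$ and $Y$ are constant, and
for $\kappa=i$ it is \eqref{polar}. We regard the curve of
Proposition~\ref{orbit} as a solution $\Gamma$ of the limit system, with
$\kappa=i$ and $Y=0$.

We check that (N2) applies at both nodes of $\Gamma$. Near the Alfv\'en node
$\Delta\ne0$. So \eqref{layer} has the form \eqref{node} with $\xi=M$,
$\eta=\phi$, $\zeta=(b,\kappa,Y)$, and its coefficients converge smoothly.

Near the fast node $M\ne0$. So every derivative in \eqref{layer} is an affine
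function of $Q$ with smooth coefficients. In the limit
$\partial(\Delta,N)/\partial(M,\phi)=b\cos\phi\neq0$, so
$(\Delta,N,b,\kappa,Y)$ are coordinates on a fixed neighbourhood. Substitute
$Q=Z/3$ and $N=Z\Delta/6$, and use $\Delta Z_X=6N_X-Z\Delta_X$. This gives the
form \eqref{node} with $\xi=\Delta$, $\eta=Z$, $\zeta=(b,\kappa,Y)$. Again the
coefficients converge smoothly, and for $\kappa=i$ the limit is \eqref{fast}.

\begin{proof}[Proof of Proposition~\ref{profile}]
Let $C_0=2|\beta^-|+2|\beta^+|+3$. Take $\ell_0$ as in Lemma~\ref{tail}, and so
large that
\[
C\ell_0^2e^{-\ell_0}<\nu:=\tfrac18\min(1,\beta_1,\re\beta^+).
\]
We also require that the two ends of $\Gamma$ contain points $\Gamma(X_-)$ and
$\Gamma(X_+)$, with $M=e^{\ell_0}$ and $M=-e^{\ell_0}$ respectively, beyond
which $M$ is monotone and $|\bb+i\log|M|-\beta^\pm|<\nu$.

\emph{Entering the layer.} Start with the solution of Lemma~\ref{centre}. We
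have $\ell(y_1)\to\infty$ as $\e\to0$, so Lemma~\ref{tail}(i) continues the
solution until $\ell=\ell_0$. Along the way $v=1+o(1)\e$ and
\[
|\alpha_\pm\mp\beta_1/2|\le C\ell^2e^{-\ell}+o(1).
\]
By \eqref{lower}, $|B|\ge C^{-1}\e$ up to this point.

On each bounded interval of $\ell\geq\ell_0$ we have $Y=o(1)$ and
$M=\frac14v(a+y)^2e^\ell=e^\ell(1+o(1))$. The identity
\begin{equation}\label{KF}
K=-i\Omega F_-+i\Omega v(a-y)B
\end{equation}
gives $\kappa=i+o(1)$ there. Formula \eqref{Bformula} gives
\begin{equation}\label{match}
\bb+i\ell=\alpha_+-\alpha_-+i\beta_2+o(1).
\end{equation}
Hence $|\bb+i\log M-\beta^-|\le2C\ell^2e^{-\ell}+o(1)$.

System \eqref{layer} is regular in this region. So every limit point, as
$\Omega\to0$, of the state at $\ell=\ell_0$ lies on a solution of \eqref{model}
that exists for all $M\ge e^{\ell_0}$ and satisfies $\bb+i\log M\to\beta^-$. By
Proposition~\ref{orbit}(iii), the state at $\ell=\ell_0$ is $\Gamma(X_-)+o(1)$.

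\emph{Crossing the layer.} We use continuous dependence away from the nodes, and
(N2) at the two nodes. This continues the solution as a $C^k$ curve that stays
within $o(1)$ of $\Gamma$, with bounded $X$-derivative and bounded $Q$, up to the
state $\Gamma(X_++1)+o(1)$. Since $\bb\ne0$ on $\Gamma$, we have
$|B|\ge C^{-1}\e$ on this part. The functions $v$, $B$ and $w=K/(i\Omega)+yvB$
are $C^k$ in $y$, and they satisfy \eqref{P} at the two sonic points by
continuity. The variation of $(v,u,w,B)$ on this part is at most $C_\Omega\e$.

\emph{Leaving the layer.} The layer has length $O(\delta)$ in $y$. By
\eqref{alphaeq} and \eqref{KF}, $\alpha_-'$ is bounded there, so $\alpha_-$
changes by $o(1)$. At the exit we have $y>a$, $v=1+o(1)\e$, and
$\ell=\log|M|+o(1)\geq\ell_0$. Solving \eqref{Bformula} for $\alpha_+$ shows
that $\alpha_+$ is bounded and that \eqref{match} holds at the exit. Thus at the
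exit
\[
|\alpha_+-\alpha_--(\beta^+-i\beta_2)|\le\nu+o(1),\qquad|\alpha_\pm|\le C_0 .
\]
Lemma~\ref{tail}(ii) continues the solution to $y=+\infty$, with
$\re(\alpha_+-\alpha_-)\ge\re\beta^+-3\nu-o(1)$. By \eqref{lower},
$|B|\ge C^{-1}\e$ there as well.

\emph{The half-line $y<0$.} The reflection \eqref{refl} exchanges $\alpha_+$ and
$\alpha_-$. So it replaces $\beta_1$ by $-\beta_1$ in the conclusion of
Lemma~\ref{centre}. The mirror curve has the limit
$-\overline{\beta^-}=-\beta_1+i\beta_2$, and condition \eqref{phase} involves
only $\beta_2$ and $|\mu|$. The same argument therefore applies to the reflected
solution, with the mirror curve in place of $\Gamma$.

Adding the variation bounds for the pieces completes the proof.
\end{proof}

\section{Proof of the theorems}\label{end}

Given $\bar p$ close to $1/\gamma$, define $\Omega$ by $c_*^2=\gamma\bar p$.
Then $\Omega$ is small, and from now on it is fixed. Take the profile of
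Proposition~\ref{profile}, and let $U^s$ be the solution \eqref{ansatz}. It is
$C^k$ on $[0,1)\times\R$ and satisfies (b).

\emph{The far field.} For $|y|\ge2$, equations \eqref{P} and \eqref{PK} express
$y\partial_y(v,u,w,B)$ as a smooth function of $(1/y,v,w,B,\mu)$. This function
vanishes when $w=B=0$ and $\mu=0$. Hence
\begin{equation}\label{far}
|(y\partial_y)^j(v,u,w,B)|\le C_{\Omega,j}\,\e\qquad(|y|\ge2,\ j\ge1),
\end{equation}
which gives (c). The same equations show that, as $|y|\to\infty$,
\[
v'=-\mu y^{-2}+O(y^{-4}),\qquad yB'+i\Omega B\to0,\qquad
y(vB)'+i\Omega vB\to0 .
\]
Since $|B|$ is bounded below, $|B'|$ and $|(vB)'|$ are at least a positive
multiple of $1/|y|$ for large $|y|$. Integrating over $|y|\le1/(1-t)$ gives (d).
If $\mu=0$, then $u'=yv'$ is integrable. Together with \eqref{ansatz} this gives
(e).

\emph{The cutoff.} Let $R=1/\e$. Choose a smooth $\chi:\R\to[\frac12,3]$ with
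$\chi(s)=s$ on $[1,2]$ and $\chi=1$ outside $(\frac12,3)$. Consider the data
\[
V_0(x)=U^s\big(0,R\chi(x/R)\big).
\]
By \eqref{far}, as a function of $x/R$ these data are a smooth, compactly
supported perturbation of a constant state near $\bar U$, of size at most
$C_\Omega\e$ in $H^3$.

We apply the local existence theorem for symmetrizable hyperbolic systems
\cite[Chapter 2]{Ma} in the variables $(t/R,x/R)$. It gives a smooth solution
$V$ for $0\le t/R\le t_0$, with $t_0>0$ independent of $\e$, whose first
derivatives in these variables are at most $C_\Omega\e$. For small $\e$,
therefore, $V$ exists for $0\le t\le1$ and satisfies
\[
|V-V_0|\le C_\Omega\e/R=C_\Omega\e^2 .
\]
In particular the magnetic field of $V$ is still bounded below by a multiple of
$\e$.

All characteristic speeds are less than $2$ in absolute value. By finite speed
of propagation, $V=U^s$ for $R+2\le x\le2R-2$ and $t<1$, and $V$ is constant for
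$x\ge3R+2$. Replace $U^s$ by $V$ for $x\ge3R/2$, and do the same on the left.
The resulting solution $U$ satisfies (b)--(e).

By Proposition~\ref{profile} and \eqref{far},
\[
\TV U(0,\cdot)\le C_\Omega\,\e\log(1/\e).
\]
Also $U(0,0)\to\bar U$ as $\e\to0$. So (a) holds once $\e$ is a small enough
member of the sequence defined by \eqref{phase}, and then every $|\mu|\le\e^3$
is allowed. This proves Theorem~\ref{main}.

The same cutoff applies to the solution of Section~\ref{s3}. For $|y|\geq 3$ its
derivatives $(y\partial_y)^j(W,V,Z)$, $j\ge1$, are bounded, and the Jacobian
does not depend on $u$. So $t_0$ and the bound on the speeds are independent of
$R$, and it suffices to take $R$ large. This completes the proof of
Theorem~\ref{three}. \qed

\end{document}
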